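# The log-concave maximum likelihood estimator on the whole line: Local optimality and exact uniform rates

Claude

*Autonomous unpublished manuscript*

We study the maximum likelihood estimator of an arbitrary log-concave density $f$ on the real line. At any point, the estimator lies between the lower and upper envelopes of a Hellinger ball of radius $O_{\rm p}(n^{-1/2})$ around $f$. With radius $C(\log(n)/n)^{1/2}$, this holds at all points simultaneously. The bounds are non-asymptotic, have universal constants and need no smoothness. For smooth, strictly curved log-densities, we find the exact constant in the uniform rate $(\log(n)/n)^{2/5}$. We also settle both conjectures of Dümbgen and Rufibach (2009). The estimated and empirical distribution functions are asymptotically equivalent on an interval if and only if $\log f$ is strictly concave there, whereas the asymptotic version of Marshall's inequality is false.

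*Keywords:* adaptivity; exponential inequality; gap problem; Kiefer–Wolfowitz theorem; local modulus of continuity; Marshall's lemma; shape constraints

## 1. Introduction

A shape-constrained density estimator has no bandwidth, so the amount of smoothing at each point is decided by the likelihood alone. It is natural to ask how good that decision is. For monotone densities, much is known. The integrated Grenander estimator is never farther from the truth than the empirical distribution function (Marshall (1970)), the two are asymptotically equivalent under curvature conditions (Kiefer and Wolfowitz (1976)), and the supremum error of the density estimator has a known limit law (Durot *et al.* (2012)).

For a log-concave density $f=\exp\varphi$, the basic result on the maximum likelihood estimator $\hat f_n=\exp\hat\varphi_n$ is Theorem 4.1 of Dümbgen and Rufibach (2009), cited below as DR. Let $\rho_n:=\log(n)/n$. If $\varphi$ is Hölder with exponent $\beta\in[1,2]$ on a fixed compact interval inside the support, then the supremum error there, away from the end-points, is $O_{\rm p}(\rho_n^{\beta/(2\beta+1)})$. DR point out that their proofs do not reach the tails, and they state two conjectures about the estimated distribution function $\hat F_n$.

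Later work established pointwise limit laws at smooth points (Balabdaoui *et al.* (2009)) and global Hellinger rates (Doss and Wellner (2016), Kim and Samworth (2016)). Kim *et al.* (2018) proved adaptation in global losses to piecewise linear $\varphi$. They also obtained a Marshall-type inequality for densities that are an exponential times a concave function. The lack of a Kiefer–Wolfowitz theorem on the line is noted in Banerjee and Samworth (2018).

The closest work on the tails is by Ryter and Dümbgen (2024). They prove uniform consistency of $\hat\varphi_n$ on $[a,b_n]$ when $n(1-F(b_n))\to\infty$ and $f$ has a jump at its right end-point. For unbounded support, under conditions on $\varphi'$, they show that $|\hat\varphi_n-\varphi|/(1+|\varphi|)$ vanishes on $[a,b_n]$ when $(1-F(b_n))/\rho_n\to\infty$. These results give no rates.

The present paper bounds the error at every point, for every log-concave $f$ and every sample size. The benchmark is the modulus of continuity of Donoho and Liu (1991), localized at the true density. Cai *et al.* (2013) and Cai and Low (2015) introduced this localization for convex regression and attained it with specially constructed procedures. We show that the log-concave maximum likelihood estimator attains it without modification.

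Section 2 introduces the estimator and the benchmark. Section 3 contains the main results, first for the density and then for the distribution function. Section 4 lists what remains open. All proofs are in the Appendix.

## 2. The estimator and a local benchmark

Let $P$ and $F$ be the distribution and distribution function of $f$. Put
$$S:=\{0<F<1\},\qquad q:=\min(F,1-F),$$
and take $f=0$ outside $S$. Let $X_1<\dots<X_n$, $n\ge2$, be the order statistics of a sample from $P$, with empirical measure $\mathbb P_n$ and empirical distribution function $\mathbb F_n$. We write $\hat P_n$ for the distribution with density $\hat f_n$, and
$$g:=\hat\varphi_n-\varphi\quad\text{on }S,\qquad \mathbb G_n:=\mathbb F_n-F.$$
The letters $c,C$ denote positive *universal* constants, which may change from line to line.

*Characterization.* We use Theorems 2.1 and 2.4 and Corollary 2.5 of DR. The function $\hat\varphi_n$ is concave, piecewise linear on $[X_1,X_n]$, and $-\infty$ elsewhere. Its *knots* are $X_1$, $X_n$ and the observations at which its slope changes. The function $D(x):=\int_{-\infty}^x(\hat F_n-\mathbb F_n)(y)\,dy$ satisfies
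$$D\le0\ \text{ everywhere};\qquad D=0\ \text{ and }\ \mathbb F_n-n^{-1}\le\hat F_n\le\mathbb F_n\ \text{ at all knots.}\tag{1}$$
A *segment* is the closed interval between two consecutive knots. Note that $g$ is convex on every segment.

*Hellinger envelopes.* Let $H^2(f,u):=\int(\sqrt f-\sqrt u)^2$. For $r>0$, define
$$L_r(x):=\inf_u u(x),\qquad U_r(x):=\sup_u u(x),$$
where $u$ ranges over all log-concave functions, not necessarily normalized, with $H^2(f,u)\le r$.

The width of this band has an explicit description. For $x\in S$, let $h_0(x):=q(x)/(3f(x))$ and
$$\delta(x,h):=2\varphi(x)-\varphi(x-h)-\varphi(x+h),\qquad 
\epsilon_r(x):=\min_{0<h\le h_0(x)}\Bigl\{\delta(x,h)+\sqrt{\frac r{hf(x)}}\Bigr\}.$$
Thus $\epsilon_r(x)$ is the best trade-off between bias and standard deviation, with the bandwidth chosen in full knowledge of $f$.

**Proposition 2.1.** *Let $x\in S$ and $0<r\le cq(x)$. Then*
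$$\max\Bigl\{\log\frac{U_r(x)}{f(x)},\ \log\frac{f(x)}{L_r(x)}\Bigr\}\le C\epsilon_r(x).$$
*Moreover, some log-concave probability density $f_1$ satisfies $H^2(f,f_1)\le r$ and $|\log f_1(x)-\varphi(x)|\ge c\,\epsilon_r(x)$.*

## 3. Uniform consistency

*Local optimality of $\hat f_n$.* The following is the central result of the paper.

**Theorem 3.1.** *Let $f$ be any log-concave density and $n\ge2$.*

(a) *For all $x\in\mathbb R$ and $r>0$,*
$$\Pr\bigl(L_r(x)\le\hat f_n(x)\le U_r(x)\bigr)\ge1-Ce^{-cnr}.$$

(b) *For all $0<r\le1$,*
$$\Pr\bigl(L_r\le\hat f_n\le U_r\ \text{on }\mathbb R\bigr)\ge1-Cne^{-cnr}.$$

The minimax order of $H^2(f,\hat f_n)$ is $n^{-4/5}$. Nevertheless, each single value of $\hat f_n$ is as accurate as if this distance were of order $n^{-1}$. Up to constants, no estimator can do better.

**Corollary 3.2.** *Let $x\in S$ and $1\le t\le cnq(x)$. Then*
$$\Pr\bigl(|\hat\varphi_n(x)-\varphi(x)|>C\epsilon_{t/n}(x)\bigr)\le Ce^{-t}.$$
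*Conversely, there is a log-concave density $f_1$ with the following property. Under $f$ or under $f_1$, any estimator of the log-density at $x$ errs by at least $c\,\epsilon_{t/n}(x)$ with probability at least $e^{-2t}/4$.*

*Explicit rates.* In the next theorem, the logarithmic factor also adapts to location and scale.

**Theorem 3.3.** *Let $t\ge1$. With probability at least $1-Ce^{-t}$, for all $x\in S$ and $0<h\le h_0(x)$,*
$$\min(|g(x)|,1)\le C\left\{\delta(x,h)+\sqrt{\frac{t+\log_+\min\{1/(hf(x)),\,nq(x)\}}{nhf(x)}}\right\}.\tag{2}$$
*For the one-sided error $\min(g(x),1)$, the term $\delta(x,h)$ may be replaced by either of $\delta(x\pm h/2,h/2)$. In particular, for all $x\in S$,*
$$\min(|g(x)|,1)\le C\Bigl(\frac{t+\log_+(nq(x))}{nq(x)}\Bigr)^{1/3}.\tag{3}$$

Taking $h=\rho_n^{1/(2\beta+1)}$ recovers both parts of DR's Theorem 4.1. On compact subsets of an open interval where $\varphi$ is linear, a fixed $h$ gives the uniform rate $n^{-1/2}$. For the standard normal density, with probability tending to one,
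$$\min(|g|,1)\le C\bigl\{(\rho_n/f)^{2/5}+(\rho_n/q)^{1/2}\bigr\}\quad\text{on }\mathbb R.$$

Inequality (3) determines the exact range of consistency. For every log-concave $f$ and $0<K_n\le n/2$,
$$\sup\{|\hat\varphi_n(x)-\varphi(x)|:q(x)\ge K_n/n\}\to_{\rm p}0\quad\text{if and only if}\quad K_n\to\infty.$$
The condition is necessary because $\hat f_n$ vanishes to the right of $X_n$, and $\Pr(1-F(X_n)>K/n)\to e^{-K}$.

*Exact constants.* In the smooth case, the upper bound of DR can be replaced by a limit. It shows that the factor $n$ in Theorem 3.1(b) cannot be dropped.

**Theorem 3.4.** *Suppose that $\varphi$ is twice continuously differentiable with $\varphi''<0$ near a non-degenerate compact interval $T\subset S$. Let $\sigma:=(|\varphi''|/f^2)^{1/5}$. Then, almost surely,*
$$\rho_n^{-2/5}\max_T\frac{\hat\varphi_n-\varphi}{\sigma}\to\Bigl(\frac9{16}\Bigr)^{1/5},\qquad
\rho_n^{-2/5}\max_T\frac{\varphi-\hat\varphi_n}{\sigma}\to\Bigl(\frac9{128}\Bigr)^{1/5}.$$
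*Moreover, $\liminf_n\rho_n^{-3/5}\sup_T|\hat F_n-\mathbb F_n|>0$ almost surely.*

*The gap problem and consistency of $\hat F_n$.* For an interval $T\subset S$, let $\pi_n(T)$ be the largest $P$-measure of the intersection of $T$ with a segment. The choice $T=S$ is allowed below. It gives statements on the whole line, since $\hat F_n=\mathbb F_n$ outside $S$.

**Theorem 3.5.** *Let $f$ be any log-concave density and $T\subset S$ any non-degenerate interval.*

(a) *For all $n\ge2$ and $s>0$, we have $\Pr(\sqrt n\,\|\hat F_n-F\|_\infty\ge s)\le Ce^{-cs^2}$.*

(b) *We have $\sup_T|\hat F_n-\mathbb F_n|=o_{\rm p}(n^{-1/2})$ if and only if $\varphi$ is strictly concave on $T$.*

(c) *Suppose that, for some $\kappa>0$, $\varphi'(x+)-\varphi'(y-)\ge\kappa\int_x^yf^2$ for all $x<y$ in $T$. Then*
$$\pi_n(T)=O_{\rm p}(\rho_n^{1/5})\qquad\text{and}\qquad\sup_T|\hat F_n-\mathbb F_n|=O_{\rm p}(\rho_n^{3/5}).$$

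Part (b) proves the conjecture in Section 5 of DR, together with its converse. On compact intervals, the hypothesis of (c) is the curvature condition of DR's Theorems 4.3 and 4.4. Their exponents $\beta/(4\beta+2)$ and $3\beta/(4\beta+2)$ thus improve to $1/5$ and $3/5$, with no Hölder assumption. By Theorem 3.4, the exponent $3/5$ is exact. The hypothesis holds with $T=S$ for the normal, logistic and Gumbel densities, and for gamma densities with shape parameter greater than one.

*Marshall's inequality.* On the basis of simulations, DR conjectured that $\|\hat F_n-F\|_\infty\le\|\mathbb F_n-F\|_\infty$ with probability tending to one. This fails even for the normal and Gumbel distributions.

**Theorem 3.6.** *If $\varphi$ is twice continuously differentiable with $\varphi''<0$ on some non-empty open interval, then*
$$\liminf_{n\to\infty}\Pr\bigl(\|\hat F_n-F\|_\infty>\|\mathbb F_n-F\|_\infty\bigr)>0.$$

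## 4. Outlook

We have not tried to make the universal constants small, and sharp values would be needed for confidence bands. Theorem 3.4 gives only the first-order term of the supremum error. A limit law, as in Durot *et al.* (2012), is not proved here. The arguments are univariate throughout, because they rest on the convexity of $g$ between knots.

## Appendix: Auxiliary results and proofs

### A.1. Facts about log-concave densities and the estimator

We use three standard facts.

**(F1)** The function $f\circ F^{-1}$ is concave on $(0,1)$, since its derivative is $\varphi'\circ F^{-1}$. Consequently, $f$ varies by a factor of at most 3 on the *middle half* of any interval, meaning the part between its conditional quartiles.

Concavity also gives $|f(y)/f(x)-1|\le|F(y)-F(x)|/q(x)$. Hence, for $|y-x|\le h_0(x)$, we have $y\in S$ and
$$|F(y)-F(x)|\le\frac{q(x)}2,\qquad\frac12\le\frac{f(y)}{f(x)}\le\frac32,\qquad|\varphi(y)-\varphi(x)|\le\frac{|y-x|}{h_0(x)}.$$
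In particular, $\delta(x,h)\le2h/h_0(x)$. The choice $h=h_0(x)(r/q(x))^{1/3}$ then gives $\epsilon_r(x)\le4(r/q(x))^{1/3}$ for $r\le q(x)$.

**(F2)** The hazard rate $f/(1-F)$ is non-decreasing (DR, Lemma A.2). So $1-F(x+s)\le(1-F(x))\exp\{-sf(x)/(1-F(x))\}$ for $s\ge0$.

**(F3)** A log-concave random variable $Z$ with mean 0 and variance 1 has density at most 1, and $\Pr(|Z|>s)\le e^{1-s}$ (Lovász and Vempala (2007), Section 5). Hence $k=\alpha+\beta Z\not\equiv0$ satisfies
$$\Pr\bigl(|k|\le c(|\alpha|+|\beta|)\bigr)\le1/4\qquad\text{and}\qquad(\mathbb Ek^4)^{1/4}\le C\,\mathbb E|k|.$$
This applies to $P$ conditioned on any interval.

The estimator enters through the following variant of Lemma A.4 of DR.

**Lemma A.1.** *Let $a<b$ be knots, and let $k$ be Lipschitz on $[a,b]$ and convex on each segment in $[a,b]$. Let $I$ consist of $(a,b)$ and those end-points at which $k\ge0$. Then $\int_Ik\,d\hat P_n\le\int_Ik\,d\mathbb P_n$.*

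**Proof.** Put $E:=\hat F_n-\mathbb F_n$. Integration by parts gives
$$\int_{(a,b)}k\,dE=k(b)E(b-)-k(a)E(a)-\int_a^bk'(y)E(y)\,dy.$$
On each segment, $-\int k'E=\int D\,dk'\le0$ by (1). Also by (1), both $E(b-)$ and $-E(a)$ lie in $[0,1/n]$. So the left side is at most $(k(a)_++k(b)_+)/n$, which is the contribution of the end-points to $\int_Ik\,d\mathbb P_n$. □

### A.2. Deviations on a fixed interval

In the next two lemmas, $I$ ranges over intervals whose closure is a compact subset of $S$. Both lemmas also hold with left and right interchanged. Related maximal inequalities for truncated moments appear in Ryter and Dümbgen (2024).

**Lemma A.2.** *Let $k$ have constant sign and be locally bounded on $S$. Fix $m\in S$ and $r>0$. With probability at least $1-2e^{-nr}$, all $I$ with left end-point $m$ satisfy*
$$\int_Ik\,d\mathbb P_n-\int_I(e^k-1)\,dP<r.$$

**Proof.** Let $\Pi$ be the point process of the first $N$ terms of an i.i.d. sequence from $P$, where $N$ is an independent Poisson variable with mean $n$. Then
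$$\exp\Bigl\{\int_{[m,b]}k\,d\Pi-n\int_m^b(e^k-1)\,dP\Bigr\}$$
is a martingale in $b$ with mean one. By Ville's maximal inequality, the exceptional event, with $\Pi/n$ in place of $\mathbb P_n$, has probability at most $e^{-nr}$.

This event is preserved by adding points if $k\ge0$, and by deleting points if $k\le0$. Since $n$ is a median of $N$, passing to fixed sample size costs a factor of at most 2. □

**Lemma A.3.** *Let $J=[m,d]\subset S$ have mass $p=P(J)>0$, and let $\lambda>0$. With probability at least $1-C\exp\{-cnp\min(\lambda,\lambda^2)\}$,*
$$\Bigl|\int_Ik\,d(\mathbb P_n-P)\Bigr|\le\lambda\Bigl(\frac p{P(I)}\Bigr)^{1/4}\int_I|k|\,dP$$
*for all linear functions $k$ and all $I\supset J$ with left end-point $m$.*

**Proof.** For $j\ge1$ with $2^{j-1}p\le1-F(m)$, let $I_j$ be the interval with left end-point $m$ and mass $p_j:=\min(2^jp,1-F(m))$. Let $Z_j$ be the increasing linear function with mean 0 and variance 1 under $P(\cdot\mid I_j)$.

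Let $k_0$ be one of $1$, $Z_j^+$, $Z_j^-$. By (F3),
$$\int_{I_j}(e^{sk_0}-1-sk_0)\,dP\le Cs^2p_j\qquad\text{for }|s|\le1/4.$$
Given $\eta>0$, apply Lemma A.2 to $sk_01_{I_j}$ with $s=\pm c\min(\eta,1)$. With probability at least $1-12\exp\{-cnp_j\min(\eta,\eta^2)\}$, we obtain
$$\Bigl|\int_Ik_0\,d(\mathbb P_n-P)\Bigr|\le\eta p_j$$
for all three $k_0$ and all $I\subset I_j$ starting at $m$.

Every $I$ in the lemma satisfies $2^{j-1}p\le P(I)\le p_j$ for some $j$, so $P(I\mid I_j)\ge1/2$. Writing $k=\alpha+\beta Z_j$, (F3) gives $\int_I|k|\,dP\ge c(|\alpha|+|\beta|)p_j$. It therefore suffices to take $\eta=c\lambda2^{-j/4}$.

The total failure probability is at most $12\sum_j\exp\{-cnp\,2^{j/2}\min(\lambda,\lambda^2)\}$. This has the required size when $np\min(\lambda,\lambda^2)\ge1$, and otherwise the claim is trivial. □

The next lemma is the key estimate. Its proof uses piecewise linear caricatures of $g$, a method due to Dümbgen *et al.* (2004) and DR. Here they are anchored at a fixed interval and measured against the local mass of $P$. This removes both the logarithm and the restriction to compact sets.

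**Lemma A.4.** *For every interval $J\subset S$,*
$$\Pr(g\ge\epsilon\text{ on }J)\le C\exp\{-cn(e^{\epsilon/2}-1)^2P(J)\},\qquad\epsilon>0,\tag{A.1}$$
$$\Pr(g\le-\epsilon\text{ on }J)\le C\exp\{-cn\epsilon^2P(J)\},\qquad0<\epsilon\le1.\tag{A.2}$$

**Proof.** We may replace $J$ by its middle half $[x_1,x_2]$.

*Proof of (A.1).* Let $m$ be the conditional median of $J$. On the event in question, $m$ lies in a segment $[a,b]$. By convexity, $g\ge g(m)$ on $[m,b]$ or on $[a,m]$. We treat the first case, the other being symmetric.

Here $g\ge\epsilon$ on $[x_1,b]$. Lemma A.1, applied to $(y-x_1)_+$ on $[X_1,b]$, gives
$$\int_{[x_1,b]}(y-x_1)\,d\mathbb P_n\ge e^\epsilon\int_{x_1}^b(y-x_1)\,dP.$$
This violates the inequality of Lemma A.3 for the interval $[x_1,m]$ and $\lambda=(e^\epsilon-1)/2$. Finally, $\min(\lambda,\lambda^2)\ge(e^{\epsilon/2}-1)^2/4$.

*Proof of (A.2).* By affine equivariance, assume $J=[-3,3]$. By (F1), each unit subinterval has mass at least $cP(J)$. So, except with probability $2e^{-cnP(J)}$, both $[-3,-2]$ and $[2,3]$ contain observations.

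Suppose that $g\le-\epsilon$ on $J$, and let $b$ be the smallest knot in $[2,\infty)$. Then $g$ is convex on $[2,b]$. Let $v:=b$ if $g(b)\le0$, and otherwise let $v$ be the zero of $g$ in $(2,b)$. Put $k(y):=y/v-1$ on $[0,b]$. By convexity,
$$g\le\epsilon k\le0\ \text{ on }[0,v],\qquad 0\le\epsilon k\le g\ \text{ on }(v,b].$$
Since $k\ge-1$, this gives $k(e^g-1)\ge\epsilon k^2/2$ on $[0,b]$. Also, $|k|\ge1/2$ on $[0,1]$.

Define $k$ in the same way on $[a,0]$, where $a$ is the largest knot in $(-\infty,-2]$. The resulting function is convex on $[a,b]$. By Lemma A.1,
$$\int_Ik\,d(\mathbb P_n-P)\ge\frac\epsilon2\int_Ik^2\,dP\tag{A.3}$$
for an interval $I$ with end-points $a,b$. Hence (A.3) also holds for one of the two halves of $I$. By symmetry, suppose it is the right half, and call that half $I$.

Let $p:=P[0,1]$ and $N^2:=\int_Ik^2\,dP/P(I)$. By (F3),
$$\frac p{16P(I)}\le\frac1{P(I)}\int_Ik^4\,dP\le CN^4.$$
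Therefore
$$\Bigl(\frac p{P(I)}\Bigr)^{1/4}\int_I|k|\,dP\le CN^2P(I)=C\int_Ik^2\,dP.$$
So (A.3) violates the inequality of Lemma A.3 for $[0,1]$ and $\lambda=c\epsilon$. □

We next replace the constant threshold by the distance from $\varphi$ to a line.

**Lemma A.5.** *Let $\ell$ be linear, let $J\subset S$ be an interval, and put $\mu:=\int_J(e^{\ell/2}-\sqrt f)^2$.*

(a) *If $\ell<\varphi$ on $J$, then $\Pr(\hat\varphi_n\le\ell\text{ on }J)\le Ce^{-cn\mu}$.*

(b) *If $J=[x,w]$, $\ell>\varphi$ on $[x,w)$ and $\ell(w)=\varphi(w)$, then $\Pr(\hat\varphi_n\ge\ell\text{ on }J)\le Ce^{-cn\mu}$.*

**Proof.** Assume $\mu>0$.

(a) The function $\pi(s):=P(J\cap\{\varphi-\ell\ge s\})$ is log-concave, since marginals of log-concave functions are log-concave (Prékopa (1973)). Let $s_0:=\sup\{s\le1:\pi(s)\ge\pi(0)/2\}>0$. Then $\pi(s)\le\pi(0)2^{-s/s_0}$ for $s_0<s\le1$. Hence
$$\mu\le\int_J\min(\varphi-\ell,1)^2\,dP=\int_0^12s\,\pi(s)\,ds\le Cs_0^2\,\pi(s_0/2).$$
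Apply (A.2) with $\epsilon=s_0/2$ to the interval $J\cap\{\varphi-\ell\ge\epsilon\}$.

(b) The function $\Delta:=\ell-\varphi$ is convex, and it is decreasing on $S\cap(-\infty,w]$. Choose $x<y<z<w$ that split $\mu=\int_J(e^{\Delta/2}-1)^2\,dP$ into three equal parts. Put $\theta:=1/\max(2,\Delta(y))$.

Suppose that $g\ge\Delta$ on $J$, and let $a$ be the largest knot in $(-\infty,z]$. For $k=\Delta$ or $k=\theta\Delta$, the function $k1_{(-\infty,w]}$ is convex and non-negative on $S$. Lemma A.1 on $[a,X_n]$ gives
$$\int_{[a,w]}k\,d\mathbb P_n-\int_a^w(e^k-1)\,dP\ge\int_a^w(ke^g-e^k+1)\,dP.\tag{A.4}$$
We shall use the inequality $se^s-e^s+1\ge(e^{s/2}-1)^2$.

*Case 1: $a\ge x$.* Take $k=\Delta$. The integrand on the right of (A.4) is at least $(e^{\Delta/2}-1)^2$, so the right side is at least $\mu/3$. By Lemma A.2, this case has probability at most $2e^{-n\mu/3}$.

*Case 2: $a<x$ and $g\ge\theta\Delta$ on $[a,x]$.* Take $k=\theta\Delta$. The integrand is non-negative on $[a,w]$. On $[x,y]$, it is at least
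$$\theta\Delta e^\Delta-e^{\theta\Delta}+1\ge\theta(\Delta e^\Delta-e^\Delta+1)\ge\tfrac12(e^{\Delta/2}-1)^2.$$
The last step is immediate if $\theta=1/2$. Otherwise $\Delta\ge1/\theta>2$ on $[x,y]$, and the middle term is at least $e^\Delta(\Delta-1)/\Delta\ge e^\Delta/2$. By Lemma A.2, this case has probability at most $2e^{-n\mu/6}$.

*Case 3: $a<x$ and $g<\theta\Delta$ somewhere in $[a,x)$.* The function $g-\theta\Delta=\hat\varphi_n-\theta\ell-(1-\theta)\varphi$ is convex on $[a,z]$. It is negative at a point left of $x$ and positive at $x$, so it increases on $[x,z]$. Consequently,
$$g\ge\epsilon:=(1-\theta)\Delta(y)=\max\{\Delta(y)/2,\ \Delta(y)-1\}\quad\text{on }[y,z].$$
Here $e^{\epsilon/2}-1\ge(e^{\Delta(y)/2}-1)/3$. Since $\Delta\le\Delta(y)$ on $[y,z]$, we get $(e^{\epsilon/2}-1)^2P[y,z]\ge\mu/27$. Now apply (A.1). □

### A.3. Proof of the envelope theorem

**Proof of Theorem 3.1(a).** For $x\notin S$, almost surely $\hat f_n(x)=0=L_r(x)$. So let $x\in S$. Given a level $\zeta>0$, write $\ell_s(y):=\log\zeta+s(y-x)$ and
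$$B_-(s):=\int_{-\infty}^x(\sqrt f-e^{\ell_s/2})_+^2,\qquad B_+(s):=\int_x^\infty(\sqrt f-e^{\ell_s/2})_+^2.$$
Both functions are continuous in $s$.

*Lower envelope.* Let $0<\zeta<L_r(x)$. The difference $B_--B_+$ tends to $-(1-F(x))$ as $s\to-\infty$, and to $F(x)$ as $s\to\infty$. Choose $s$ with $B_-(s)=B_+(s)$.

The log-concave function $\min(f,e^{\ell_s})$ has value $\zeta<L_r(x)$ at $x$. Hence $B_-(s)=B_+(s)>r/2$.

If $\hat f_n(x)\le\zeta$, concavity forces $\hat\varphi_n\le\ell_s$ on $(-\infty,x)$ or on $(x,\infty)$. By Lemma A.5(a), each alternative has probability at most $Ce^{-cnr}$. Let $\zeta\uparrow L_r(x)$.

*Upper envelope.* Let $\zeta>U_r(x)$, and put
$$s^*:=\sup_{y>x}\frac{\varphi(y)-\log\zeta}{y-x}\le\varphi'(x+).$$
For $s<s^*$, the set $\{y>x:\ell_s(y)<\varphi(y)\}$ is a non-empty interval $(w_s,w_s')$, where $x<w_s\in S$. The function
$$A(s):=\int_x^{w_s}(e^{\ell_s/2}-\sqrt f)^2$$
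is continuous, positive and non-decreasing, and it tends to 0 as $s\to-\infty$. Meanwhile, $B_+(s)$ tends to $1-F(x)$ as $s\to-\infty$ and to 0 as $s\uparrow s^*$. Choose $s<s^*$ with $A(s)=B_+(s)$.

Define $\log u:=\ell_s$ on $[x,w_s')$ and $\log u:=\varphi$ on $[w_s',\infty)$. This is concave on $[x,\infty)$, since it equals $\min(\ell_s,\varphi)$ on $(w_s,\infty)$.

Make the mirror construction on $(-\infty,x]$. There the slope at $x$ is at least $\varphi'(x-)\ge s$. So $u$ is log-concave on $\mathbb R$, with $u(x)=\zeta>U_r(x)$. It follows that $H^2(f,u)>r$.

One of the two half-lines, say the right one, contributes more than $r/2$ to $H^2(f,u)$. Thus $A(s)=B_+(s)>r/4$. Note that all these choices are deterministic.

Suppose that $\hat f_n(x)\ge\zeta$. If $\hat\varphi_n(w_s)\ge\ell_s(w_s)$, then $\hat\varphi_n\ge\ell_s$ on $[x,w_s]$. Otherwise $\hat\varphi_n\le\ell_s$ on $(w_s,w_s')$. By Lemma A.5, both events have probability at most $Ce^{-cnr}$. Let $\zeta\downarrow U_r(x)$. □

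**Proof of Theorem 3.1(b).** We may assume that $nr\ge1$, that $\sup f=1$ and that $F(0)=1/2$. Then $f\ge q$ by (F1). By (F2) and its mirror image, $P(|X|>K)\le e^{-K}$.

Take $K:=nr+\log n$. Except with probability $e^{-nr}$, $\hat f_n$ vanishes outside $[-K,K]$. So does $L_r$, because $H^2(f,f1_{[-K,K]})\le1/n\le r$.

Next we bound $M:=\max\hat f_n$. Apply (A.2) with $\epsilon=1$ to the quantile intervals $F^{-1}[1/5,2/5]$ and $F^{-1}[3/5,4/5]$. Except with probability $Ce^{-cn}$, each contains a point where $\hat f_n\ge1/(5e)$. One of these points, $z$, is at distance at least $1/10$ from a mode $x^*$ of $\hat f_n$. Log-concavity gives $|z-x^*|(M\hat f_n(z))^{1/2}\le1$ (DR, Lemma A.1). So $M\le M_0:=500e$.

Let $r':=\eta r$, with $\eta$ a small universal constant. Cover $[-K,K]$ by a grid of mesh $r'$, which needs at most $Cn^2$ points. By part (a), $L_{r'}\le\hat f_n\le U_{r'}$ on the grid, except with probability $Cn^2e^{-cnr}$.

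If $x$ lies between neighbouring grid points $x_1,x_2$, then
$$\min_i\hat f_n(x_i)\le\hat f_n(x)\le\gamma\max_i\hat f_n(x_i),\qquad\gamma:=(1-2M_0r')^{-1}.$$
This follows from unimodality unless $x^*\in[x_1,x_2]$. In that case, suppose that $\hat F_n(x^*)\le1/2$, the other case being symmetric. Concavity of $\hat f_n\circ\hat F_n^{-1}$ then gives $\hat f_n(x_2)\ge M(1-2Mr')$.

Finally, $H^2(f,f(\cdot+s))\le\int|f-f(\cdot+s)|\le2|s|$. If $\eta$ is small enough, a function $u$ with $H^2(f,u)\le r'$ may thus be shifted by at most $r'$, and multiplied by $1$ or $\gamma$, without leaving the ball $H^2\le r$. Hence $L_r(x)\le L_{r'}(x_i)$ and $\gamma U_{r'}(x_i)\le U_r(x)$.

This proves the claim with failure probability at most $\min(1,Cn^2e^{-cnr})$, which is bounded by its own square root. □

### A.4. Proofs of the explicit bounds

The following is a local form of an inequality of Dümbgen (1998); see Lemma A.3 of DR.

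**Lemma A.6.** *Let $x\in S$, $0<h\le h_0(x)$ and $\epsilon>0$, and let $\psi$ be concave. Suppose that*
$$|\psi(x)-\varphi(x)|\ge\epsilon\ge8\delta(x,h),$$
*or that $\psi(x)-\varphi(x)\ge\epsilon\ge8\delta(x\pm h/2,h/2)$ for one of the signs. Then there is an interval $J\subset[x-h,x+h]$ with $P(J)\ge hf(x)/8$ on which $\psi-\varphi\ge\epsilon/8$, or on which $\psi-\varphi\le-\epsilon/8$.*

**Proof.** Work on $[x-h,x+h]$ under the first assumption. Under the second, work without loss of generality on $[x,x+h]$. A tangent $\ell$ to $\varphi$ at the midpoint satisfies $0\le\ell-\varphi\le\epsilon/8$ on this interval. Put $\chi:=\psi-\ell$, which is concave.

If $\psi(x)-\varphi(x)\le-\epsilon$, then $\chi\le-\epsilon$ on $[x-h,x]$ or on $[x,x+h]$.

If $\psi(x)-\varphi(x)\ge\epsilon$, then $\chi(x)\ge7\epsilon/8$. Either $\chi(x+h/2)\ge-\epsilon/4$, in which case $\chi\ge5\epsilon/16$ on $[x,x+h/4]$, or else $\chi\le-\epsilon/4$ on $[x+h/2,x+h]$.

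In every case we have a suitable interval of length at least $h/4$. On it, $f\ge f(x)/2$ by (F1). □

**Proof of Proposition 2.1.** We omit the argument $x$ from $q$, $h_0$ and $\epsilon_r$.

Let $h$ attain the minimum in $\epsilon_r$, and put $\epsilon:=C_1\epsilon_r$ with $C_1\ge8$ large. By (F1), $\epsilon\le1$ when $r\le cq$. If $u$ is log-concave and $|\log u(x)-\varphi(x)|\ge\epsilon$, then Lemma A.6 gives
$$H^2(f,u)\ge c\epsilon^2hf(x)\ge cC_1^2r>r.$$
This proves the first claim.

For the second claim, we construct a log-concave $u$ with $H^2(f,u)\le r/4$. We then set $f_1:=u/\int u$, which satisfies $H(f,f_1)\le2H(f,u)$. Let $h_1:=h_0/2$.

*Case 1: $\delta(x,h_1)^2h_1f(x)\ge r/4$.* Choose $h\le h_1$ such that $\delta:=\delta(x,h)$ satisfies $\delta^2hf(x)=r/4$. Then $\epsilon_r\le3\delta$ and $\delta\le1$.

Obtain $\log u$ by replacing $\varphi$ with its chord on $[x-h,x+h]$. This lowers $\varphi$ by $\delta/2$ at $x$, and nowhere by more than $\delta$. The interval has mass at most $3hf(x)\le1/4$. Hence $H^2(f,u)\le r/4$ and $\int u\ge1-\delta/4$, so that $\log f_1(x)\le\varphi(x)-\delta/6$.

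*Case 2: otherwise.* Now $\epsilon_r\le C(r/q)^{1/2}$. There is a convex $k\ge0$ with
$$\Bigl|k(x)-\int k\,dP\Bigr|\ge\frac12,\qquad\int k^2\,dP\le Cq.$$
To see this, assume by symmetry that $q=1-F(x)$. If $q$ is below a small universal constant, take $k(y)=(y-x+h_0)_+/h_0$, and use (F1) and (F2). Otherwise take $k(y)=|y-x|/\int|z-x|\,dP(z)$, and use (F3).

Put $u:=fe^{-\theta k}$ with $\theta:=c(r/q)^{1/2}$. Then $H^2(f,u)\le\theta^2\int k^2\,dP/4\le r/4$. Moreover, $|\log\int u+\theta\int k\,dP|\le C\theta^2$. So $|\log f_1(x)-\varphi(x)|\ge\theta/4$. □

**Proof of Corollary 3.2.** The upper bound follows from Theorem 3.1(a) with $r=Ct/n$, Proposition 2.1, and the inequality $\epsilon_{Kr}\le K^{1/2}\epsilon_r$ for $K\ge1$.

For the lower bound, take $f_1$ from Proposition 2.1 with $r=t/n$. By Le Cam's inequality, the two error probabilities of any test between $f$ and $f_1$ sum to at least $\frac12(1-r/2)^{2n}\ge\frac12e^{-2t}$. □

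For an interval $J\subset S$ of positive mass, let $\Lambda(J):=\log_+\min\{1/P(J),\ n\sup_Jq\}$.

**Lemma A.7.** *For $t\ge1$, there is an event $\Omega_t$ of probability at least $1-Ce^{-t}$ on which the following holds. If $0<\epsilon\le1$, and $g\ge\epsilon$ on $J$ or $g\le-\epsilon$ on $J$, then*
$$n\epsilon^2P(J)\le C(t+\Lambda(J)).$$

**Proof.** Consider the dyadic quantile intervals $J=F^{-1}((i-1)2^{-j},i2^{-j})$, where $j\ge1$ and $1\le i\le2^j$. Define $\epsilon_J$ by $n\epsilon_J^2P(J)=C_1(t+\Lambda(J))$, with $C_1$ large.

Apply Lemma A.4 to those $J$ with $\epsilon_J\le1$, which requires $2^j\le n$. The total failure probability is at most
$$Ce^{-t}\sum_Je^{-3\Lambda(J)}\le Ce^{-t}\sum_{j:\,2^j\le n}\Bigl\{2^{-2j}+2\sum_{i\ge1}(ni2^{-j})^{-3}\Bigr\}\le Ce^{-t}.$$
An arbitrary interval $J$ contains a dyadic one, $J'$, with $P(J')\ge P(J)/4$. Then $\Lambda(J')\le\Lambda(J)+\log4$, and the claim follows. □

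**Proof of Theorem 3.3.** On $\Omega_t$, let $\epsilon:=\min(|g(x)|,1)$. Either $\epsilon\le8\delta(x,h)$, or Lemma A.6 supplies an interval $J$ to which Lemma A.7 applies. Since $P(J)\ge hf(x)/8$ and $\sup_Jq\le3q(x)/2$, this gives (2). The one-sided version follows in the same way.

For (3), let $\eta$ be the cube root on its right side. If $\eta\ge1$, there is nothing to prove. Otherwise take $h=\eta h_0(x)$ in (2), and use $\delta(x,h)\le2\eta$. □

### A.5. Proofs for the gap problem and for $\hat F_n$

**Lemma A.8.** *On $\Omega_t$, every interval $I$ contained in a segment satisfies*
$$\int_I\min(|g|,1)\,dP\le R(P(I)),\qquad R(p):=C\sqrt{p\,(t+\log(1/p))/n}.$$

**Proof.** Let $p:=P(I)$ and $\Gamma:=t+\log(1/p)$. For $0<\epsilon\le1$, convexity shows that $I\cap\{|g|\ge\epsilon\}$ is a union of at most three intervals, on each of which $g$ has constant sign. If one of them has mass $\pi>0$, Lemma A.7 gives
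$$n\epsilon^2\pi\le C(\Gamma+\log(p/\pi))\le4C\,\Gamma\,(p/\pi)^{1/4}.$$
Thus $\pi\le p\min\{1,(\epsilon_0/\epsilon)^{8/5}\}$, where $\epsilon_0^2:=4C\Gamma/(np)$. Integrate over $\epsilon$. □

**Proof of Theorem 3.5.** Note that $R$ is increasing on $(0,1]$. Let $x$ lie in a segment $[a,b]$ of mass $p$. Since $(f-\hat f_n)_+\le f\min(|g|,1)$, on $\Omega_t$ we have
$$(\hat F_n-F)(a)-R(p)\le(\hat F_n-F)(x)\le(\hat F_n-F)(b)+R(p).\tag{A.5}$$
Outside $[X_1,X_n]$, we have $\hat F_n=\mathbb F_n$.

*Part (a).* By (1) and (A.5), on $\Omega_t$,
$$\|\hat F_n-F\|_\infty\le\|\mathbb G_n\|_\infty+n^{-1}+C(t/n)^{1/2}.$$
The Dvoretzky–Kiefer–Wolfowitz inequality $\Pr(\sqrt n\|\mathbb G_n\|_\infty>s)\le2e^{-2s^2}$ completes the proof.

*A common bound for (b) and (c).* Write $\pi_n:=\pi_n(T)$ and
$$\omega_n(p):=\sup\{|\mathbb G_n(x)-\mathbb G_n(y)|:|F(x)-F(y)|\le p\}.$$
Suppose that $\pi_n\to_{\rm p}0$. We claim that on $\Omega_t$, apart from an event of vanishing probability,
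$$\sup_T|\hat F_n-\mathbb F_n|\le2R(\pi_n)+\omega_n(\pi_n)+n^{-1}.\tag{A.6}$$
For points of segments contained in $T$, this follows from (1) and (A.5).

Any other segment $[a,b]$ that meets $T$ contains an end-point of $T$, and that end-point lies in $S$. Once $\pi_n<P(T)$, one of the knots $a,b$ lies in $T$; say it is $b$. The set $[a,b]\cap T$ shrinks to the fixed end-point. So, by (3), $|g|\le1$ on it with probability tending to one. For $x$ in this set, Lemma A.8 gives $\int_x^b|\hat f_n-f|\le2R(\pi_n)$. Comparison with the knot $b$ yields (A.6).

*Part (b).* Let $\varphi$ be strictly concave on $T$, and let $\eta>0$. Choose finitely many non-degenerate compact intervals in $T$ such that every subinterval of $T$ with mass at least $\eta$ contains one of them.

On each chosen interval, $\varphi$ has positive uniform distance from the linear functions, while $g\to_{\rm p}0$ uniformly. So, with probability tending to one, none of them lies in a segment. Thus $\pi_n\to_{\rm p}0$.

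For fixed $t$, the right side of (A.6) is then $o_{\rm p}(n^{-1/2})$, by asymptotic equicontinuity of the empirical process. Let $t\to\infty$.

Conversely, suppose that $\varphi$ is linear on a non-degenerate compact interval in $T$ of mass less than one. Split it into consecutive non-degenerate intervals $J_1,J_2,J_3$. Since $g$ is concave there, the signs of $(\hat P_n-P)(J_i)$ cannot be $+,-,+$.

By the central limit theorem, with probability bounded away from zero, the numbers $\sqrt n(\mathbb P_n-P)(J_i)$ have these signs and exceed one in absolute value. On that event, $\sqrt n\sup_T|\hat F_n-\mathbb F_n|\ge1/2$.

*Part (c).* Take $t=2\log n$ and work on $\Omega_t$. Let a subinterval of $T$ with mass $p\ge1/n$ lie in a segment, and let $[x-2h,x+2h]$ be its middle half. There $f\ge p/(24h)$, by (F1). The hypothesis therefore gives
$$g(x-h)+g(x+h)-2g(x)=\delta:=\delta(x,h)\ge c\kappa p^2.$$

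If $g(x+h)\ge\delta/4$ or $g(x-h)\ge\delta/4$, convexity gives $g\ge\delta/4$ on an interval of length $h$ adjacent to that point. Otherwise $g(x)<-\delta/4$, and $g\le-\delta/8$ on $[x,x+h/4]$. In both cases the interval has mass at least $p/96$.

Lemma A.7 now yields $p\min(1,\kappa^2p^4)\le C\rho_n$. Hence
$$\pi_n\le C_\kappa\rho_n^{1/5}\quad\text{on }\Omega_{2\log n},\tag{A.7}$$
where $C_\kappa$ depends only on $\kappa$. By Stute (1982), $\omega_n(p_n)=O_{\rm p}\{(p_n\log(1/p_n)/n)^{1/2}\}$ for $p_n=C_\kappa\rho_n^{1/5}$. Insert this in (A.6). □

### A.6. Proof of the exact constants

Let $h:=\rho_n^{1/5}$ and
$$W_{n,x}(s):=\frac{\mathbb G_n(x+hs)-\mathbb G_n(x)}{f(x)h^3}.$$
We use the functional law of the logarithm (Deheuvels and Mason (1992); Mason (2004), Theorem 1). Since $\log(1/h)\sim(\log n)/5$, it reads as follows. For any $K>0$ and any non-degenerate compact interval $T'\subset S$, the set
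$$\{(5f(x)/2)^{1/2}\,W_{n,x}:x\in T'\}$$
converges almost surely to the compact set of functions $s\mapsto\int_0^s\xi$ with $\int_{-K}^K\xi^2\le1$. Convergence is in the Hausdorff metric for the supremum norm on $[-K,K]$.

**Proof of Theorem 3.4.** By (2), (A.7) and the Borel–Cantelli lemma, almost surely $g=O(h^2)$ uniformly near $T$, and the segments near $T$ have length $O(h)$. Fix an outcome for which this holds, and for which the functional law holds for all integers $K$ and all rational $T'$.

*Step 1: local limits.* Let $x_n\in T$ converge to $x$, and put $\kappa:=-\varphi''(x)$. Let $\mathcal C$ be the class of functions $\gamma$ such that $\gamma(s)-\kappa s^2/2$ is concave on $\mathbb R$. The functions
$$\psi_n(s):=h^{-2}\{\hat\varphi_n(x_n+hs)-\varphi(x_n)-hs\varphi'(x_n)\}$$
are concave and locally bounded, uniformly in large $n$. So any subsequence has a further subsequence along which, locally uniformly,
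$$h^{-2}g(x_n+h\,\cdot)\to\gamma\in\mathcal C,\qquad W_{n,x_n}\to\int_0^\cdot\xi,\qquad\int_{\mathbb R}\xi^2\le\frac2{5f(x)}.$$
Given $K$, we may also assume that two rescaled knots converge to finite limits $a\le-K$ and $b\ge K$.

For $\gamma^*\in\mathcal C$, the function $\psi_n(s)-\gamma^*(s)+\kappa s^2/2$ is convex on every rescaled segment. On compact sets, these functions are uniformly Lipschitz and converge to $\gamma-\gamma^*$. Apply Lemma A.1 to them, subtract the integral with respect to $P$ from both sides, and divide by $f(x_n)h^3$. Integration by parts justifies passing to the limit, and we obtain
$$\int_a^b(\gamma-\gamma^*)(\gamma-\xi)\le0.\tag{A.8}$$
Taking $\gamma^*=0$ and letting $K\to\infty$ gives $\int\gamma^2\le2/(5f(x))$. If $\xi\in\mathcal C$, taking $\gamma^*=\xi$ gives $\gamma=\xi$.

*Step 2: an extremal problem.* The following extremal shapes are those of Dümbgen (2003). Let $\epsilon_+:=(9/16)^{1/5}\sigma(x)$, $\epsilon_-:=(9/128)^{1/5}\sigma(x)$ and $l:=2(\epsilon_+/\kappa)^{1/2}$. Define
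$$\gamma_+(s):=\epsilon_+\Bigl(1-\frac{|s|}l\Bigr)\Bigl(1-\frac{2|s|}l\Bigr)1\{|s|\le l\},\qquad\gamma_-(s):=-\Bigl(\epsilon_--\frac{\kappa s^2}2\Bigr)_+.$$
Both belong to $\mathcal C$, and
$$\int\gamma_+^2=\frac{8\,\epsilon_+^{5/2}}{15\sqrt\kappa}=\frac2{5f(x)},\qquad\int\gamma_-^2=\frac{16\sqrt2\,\epsilon_-^{5/2}}{15\sqrt\kappa}=\frac2{5f(x)}.$$

Suppose that $\gamma\in\mathcal C$ and $\gamma(0)>\epsilon_+$. Then $\gamma-\gamma_+$ is concave on $[0,l]$ and positive at 0. Subtracting its secant through $0$ and $l/2$ leaves a function whose product with $\gamma_+$ is non-negative. Since $\int_0^l\gamma_+>0$ and $\int_0^ls\gamma_+(s)\,ds=0$, we get $\int_0^l\gamma_+(\gamma-\gamma_+)>0$. The same holds on $[-l,0]$. Hence $\int\gamma^2>\int\gamma_+^2$.

Suppose instead that $\gamma(0)<-\epsilon_-$. Then $\gamma-\gamma_-$ is concave on the support of $\gamma_-$ and negative at 0. Bounding it by a tangent at 0 gives $\int\gamma_-(\gamma-\gamma_-)>0$. Hence $\int\gamma^2>\int\gamma_-^2$.

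Every limit in Step 1 therefore satisfies $-\epsilon_-\le\gamma(0)\le\epsilon_+$. Choosing $x_n$ to be maximizers proves both upper bounds.

*Step 3: attainment.* Fix an interior point $x$ of $T$ and a function $\xi$ with $\int\xi^2\le2/(5f(x))$. The functional law and a diagonal argument give $x_n\to x$ with $W_{n,x_n}\to\int_0^\cdot\xi$ locally uniformly. For $\xi=\gamma_\pm$, Step 1 shows that $h^{-2}g(x_n)\to\pm\epsilon_\pm$. This proves the two limits.

Finally, take for $\xi$ a small positive multiple of $1_{[0,1]}$. Every subsequential limit of
$$h^{-3}\{(\hat F_n-\mathbb F_n)(x_n+hs)-(\hat F_n-\mathbb F_n)(x_n)\}$$
has the form $f(x)\int_0^s(\gamma-\xi)$. This is not identically zero, because $\gamma$ is continuous. The last assertion follows. □

### A.7. Proof that Marshall's inequality fails

The idea is that $\hat F_n-F$ must overshoot when $\mathbb G_n$ reaches its maximum by a step followed by a plateau.

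**Proof of Theorem 3.6.** Fix a non-degenerate compact interval $T$ inside the given open interval. Let $h:=n^{-1/5}$ and $M:=\|\mathbb G_n\|_\infty$. For $\tau\in T$, put
$$w_n(s):=h^{-3}\{\mathbb G_n(\tau+hs)-M\},\qquad u_n(s):=h^{-3}\{(\hat F_n-F)(\tau+hs)-M\}.$$
Let $w(s):=-1\{s<0\}$.

*Step 1: a plateau occurs with positive probability.* Let $E_{n,j}$ be the event that, for some $\tau\in T$,
$$|w_n(s)|\le C_f(1+|s|)\ \text{ for all }s,\qquad|w_n(s)-w(s)|\le1/j\ \text{ for }1/j\le|s|\le j.$$
We show that $\liminf_n\Pr(E_{n,j})>0$ for each $j$, with $C_f$ depending only on $f$.

By Komlós *et al.* (1975), we may assume that $\sqrt n\,\mathbb G_n=B\circ F+O_{\rm p}(n^{-1/2}\log n)$ uniformly, where $B=B_n$ is a Brownian bridge. Let $V$ maximize $B$, and put $\mathcal E(v):=B(V)-B(V+v\bmod1)$. By Vervaat (1979) and Biane (1986), $V$ is uniform and independent of $\mathcal E$. Moreover, $\mathcal E$ is a Brownian excursion, that is, it has the law of the norm of a three-dimensional Brownian bridge.

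Put $Y_+(v):=h^{-1/2}\mathcal E(hv)$ and $Y_-(v):=h^{-1/2}\mathcal E(1-hv)$, both set to zero for $v>1/h$. Writing the bridge as $W(v)-vW(1)$ shows that $(Y_+,Y_-,\mathcal E)$ converges in law to two three-dimensional Bessel processes and an excursion, all independent. For $Y_\pm$, the convergence holds in the norm $\sup_v|Y(v)|/(1+v)$.

Thus the following hold jointly, with probability bounded away from zero:

- $V\in F(T)$ and $2\mathcal E(1-V)>\max\mathcal E$; the latter means that $\max B=\max|B|$;
- $Y_\pm(v)<2+v$ for all $v$;
- $|Y_+|$ and $|Y_--1|$ are below $1/(2j)$ on a prescribed compact subinterval of $(0,\infty)$.

Take $\tau=F^{-1}(V)$. Since $\sqrt n\,h^3=h^{1/2}$, we have, uniformly in $s$,
$$w_n(s)=-Y_{{\rm sign}(s)}\bigl(|F(\tau+hs)-V|/h\bigr)+o_{\rm p}(1).$$
As $f$ is bounded, and bounded away from zero near $T$, the claim follows.

*Step 2: passage to a limit.* Suppose that the theorem is false. By Step 1 and (3), there are $n=n_j\to\infty$ and samples in $E_{n,j}$ for which $u_n\le0$ and $g\to0$ uniformly near $T$. We may assume that the associated points $\tau$ converge to some $\tau_0$. Put $6\lambda:=-\varphi''(\tau_0)f(\tau_0)>0$.

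By concavity, $\hat\varphi_n'\to\varphi'$ uniformly near $T$, and the lengths of the segments there tend to zero. Consequently, on the rescaled segments meeting any fixed compact set,
$$u_n'''(s)=(\hat f_n-f)''(\tau+hs)=6\lambda+o(1).$$
At the rescaled knots, $u_n''$ jumps downward.

Let $[a,b]$ be such a segment, with length $l$ and midpoint $m$. Put $\bar w:=1+\sup_{[a,b]}|w_n|=O(1+l)$. By (1),
$$|u_n(a)|,\ |u_n(b)|\le\bar w,\qquad\Bigl|\int_a^bu_n\Bigr|\le l\bar w,\qquad\int_a^mu_n-\int_m^bu_n\le l\bar w.$$
We now use the midpoint argument of Groeneboom *et al.* (2001). The functional
$$u\mapsto\int_a^mu-\int_m^bu+\frac l4\{u(b)-u(a)\}$$
vanishes on quadratics and equals $l^4/32$ at $(s-m)^3$. Therefore $(\lambda/32+o(1))l^4\le3l\bar w/2$, so $l=O(1)$.

On $[a,b]$, the function $u_n$ is a quadratic plus $O(l^3)$, with bounded end values and bounded mean. Hence $u_n$ is locally bounded, uniformly in $n$.

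On compact sets, $u_n'(s)-4\lambda s^2$ is eventually concave and has a bounded primitive. So a subsequence of $u_n$ converges locally uniformly, together with its derivative. The limit $u\le0$ is continuously differentiable, and $u'(s)-3\lambda s^2$ is concave.

The functions $h^{-4}D(\tau+h\,\cdot)$ have derivative $u_n-w_n$ and vanish at the rescaled knots. Along a further subsequence, they converge to a function $D_0\le0$ with $D_0'=u-w$. The zeros of $D_0$ are unbounded in both directions, and $u'''=6\lambda$ wherever $D_0<0$.

*Step 3: no such limit exists.* On $(0,\infty)$, we have $D_0'=u\le0$. Since $D_0\le0$ has arbitrarily large zeros, $D_0=u=0$ on $[0,\infty)$.

Just left of 0, we have $D_0'=u+1>0$, so $D_0<0$ there. Let $a<0$ be the largest negative zero of $D_0$. On $(a,0)$, we have $u(s)=\beta s^2+\lambda s^3$ for some $\beta$. Concavity of $u'-3\lambda s^2$ at 0 forces $\beta\ge0$, and $u\le0$ forces $\beta\le0$. Thus
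$$D_0(s)=s+\lambda s^4/4\quad\text{on }[a,0].$$
From $D_0(a)=0$, we get $\lambda a^3=-4$, and so $D_0'(a)=-3$. But $a$ maximizes $D_0$, which is differentiable on $(-\infty,0)$. This is a contradiction. □

## References

Balabdaoui, F., Rufibach, K. and Wellner, J.A. (2009). Limit distribution theory for maximum likelihood estimation of a log-concave density. *Ann. Statist.* **37** 1299–1331.

Banerjee, M. and Samworth, R.J. (2018). A conversation with Jon Wellner. *Statist. Sci.* **33** 633–651.

Biane, P. (1986). Relations entre pont et excursion du mouvement brownien réel. *Ann. Inst. H. Poincaré Probab. Statist.* **22** 1–7.

Cai, T.T. and Low, M.G. (2015). A framework for estimation of convex functions. *Statist. Sinica* **25** 423–456.

Cai, T.T., Low, M.G. and Xia, Y. (2013). Adaptive confidence intervals for regression functions under shape constraints. *Ann. Statist.* **41** 722–750.

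Deheuvels, P. and Mason, D.M. (1992). Functional laws of the iterated logarithm for the increments of empirical and quantile processes. *Ann. Probab.* **20** 1248–1287.

Donoho, D.L. and Liu, R.C. (1991). Geometrizing rates of convergence, II. *Ann. Statist.* **19** 633–667.

Doss, C.R. and Wellner, J.A. (2016). Global rates of convergence of the MLEs of log-concave and $s$-concave densities. *Ann. Statist.* **44** 954–981.

Dümbgen, L. (1998). New goodness-of-fit tests and their application to nonparametric confidence sets. *Ann. Statist.* **26** 288–314.

Dümbgen, L. (2003). Optimal confidence bands for shape-restricted curves. *Bernoulli* **9** 423–449.

Dümbgen, L., Freitag, S. and Jongbloed, G. (2004). Consistency of concave regression with an application to current-status data. *Math. Methods Statist.* **13** 69–81.

Dümbgen, L. and Rufibach, K. (2009). Maximum likelihood estimation of a log-concave density and its distribution function: Basic properties and uniform consistency. *Bernoulli* **15** 40–68.

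Durot, C., Kulikov, V.N. and Lopuhaä, H.P. (2012). The limit distribution of the $L_\infty$-error of Grenander-type estimators. *Ann. Statist.* **40** 1578–1608.

Groeneboom, P., Jongbloed, G. and Wellner, J.A. (2001). Estimation of a convex function: Characterizations and asymptotic theory. *Ann. Statist.* **29** 1653–1698.

Kiefer, J. and Wolfowitz, J. (1976). Asymptotically minimax estimation of concave and convex distribution functions. *Z. Wahrsch. Verw. Gebiete* **34** 73–85.

Kim, A.K.H., Guntuboyina, A. and Samworth, R.J. (2018). Adaptation in log-concave density estimation. *Ann. Statist.* **46** 2279–2306.

Kim, A.K.H. and Samworth, R.J. (2016). Global rates of convergence in log-concave density estimation. *Ann. Statist.* **44** 2756–2779.

Komlós, J., Major, P. and Tusnády, G. (1975). An approximation of partial sums of independent RV's and the sample DF. I. *Z. Wahrsch. Verw. Gebiete* **32** 111–131.

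Lovász, L. and Vempala, S. (2007). The geometry of logconcave functions and sampling algorithms. *Random Structures Algorithms* **30** 307–358.

Marshall, A.W. (1970). Discussion of Barlow and van Zwet's paper. In *Nonparametric Techniques in Statistical Inference* (M.L. Puri, ed.) 174–176. Cambridge Univ. Press.

Mason, D.M. (2004). A uniform functional law of the logarithm for the local empirical process. *Ann. Probab.* **32** 1391–1418.

Prékopa, A. (1973). On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* **34** 335–343.

Ryter, D.B. and Dümbgen, L. (2024). On the tails of log-concave density estimators. arXiv:2409.17910.

Stute, W. (1982). The oscillation behavior of empirical processes. *Ann. Probab.* **10** 86–107.

Vervaat, W. (1979). A relation between Brownian bridge and Brownian excursion. *Ann. Probab.* **7** 141–143.
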